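\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\spn}{span}

\title[Frequencies of visits for $\times2$ and $\times3$]{On frequencies of visits and periodic measures\\ for $\times2$ and $\times3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $a,b\ge2$ be multiplicatively independent integers. Furstenberg proved that the points $a^kb^lx$ are dense modulo one for every irrational $x$. We prove that every interval receives $T^{2-o(1)}$ of the points with $k,l\le T$. This holds for all large $T$ unless $x$ is a Liouville number, and along a sequence of $T$ for every irrational $x$. We also show that every periodic orbit with large denominator $N$ gives mass at least $(\log N)^{-o(1)}$ to every interval. Finally, we prove Furstenberg's measure conjecture for measures that are rigid at polynomial speed, a class of zero entropy which includes factors of toral rotations with any positive Sobolev regularity. The proofs rest on a quantitative form of the Subspace Theorem with polynomial dependence on the dimension.
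\end{abstract}

\maketitle

\section{Introduction}

We study orbits and invariant measures of the maps $x\mapsto ax$ and $x\mapsto bx$ on the circle $\T=\R/\Z$, where $a,b\ge2$ are multiplicatively independent integers. The main example is $a=2$, $b=3$. We ask how closely an orbit can imitate a periodic orbit other than itself.

For one map the imitation can be almost perfect. Sigmund \cite{Si} proved that specification makes periodic measures dense among invariant measures. Gelfert and Kwietniak \cite{GK} traced this, and the existence of generic points, to two mechanisms: orbit segments can be closed up, and periodic orbits can be linked. Density of periodic measures also holds for ergodic toral automorphisms \cite{Ma} and, more generally, for ergodic automorphisms of compact abelian groups with the descending chain condition \cite{Ya}.

For two commuting maps no linking is expected. Furstenberg \cite{Fu} proved that every irrational point has a dense orbit. His conjecture is that Lebesgue measure is the only non-atomic invariant measure, and a conjecture of Bourgain and Lindenstrauss says that long periodic orbits equidistribute. Both are open; see \cite{BP} and \cite[Question 4]{LV}. Rudolph \cite{Ru} and Johnson \cite{Jo} settled the measure conjecture for ergodic measures of positive entropy. A single orbit, however, need not produce any entropy.

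Write $\|x\|$ for the distance from $x$ to $\Z$, and $e(x)=e^{2\pi ix}$. Put
\[
V(x,I,T)=\#\{(k,l)\in\Z^2\colon 0\le k,l\le T,\ a^kb^lx\in I\},\qquad
\psi(T)=\exp\big(-(\log T)^{7/8}\big).
\]
Thus $\psi(T)=T^{-o(1)}$. For a periodic point $x$, let $\gamma(x)$ be the uniform measure on its orbit. Our main result is as follows.

\begin{theorem}\label{main}
Let $I\subset\T$ be a non-empty open interval, and let $\mu$ be a Borel probability measure invariant under $\times a$ and $\times b$.
\begin{enumerate}
\item If $x$ is irrational and not a Liouville number, then $V(x,I,T)\ge T^2\psi(T)$ for all large $T$.
\item If $x$ is any irrational number, then $V(x,I,T)\ge T^2\psi(T)$ for infinitely many $T\in\N$.
\item There is $N_0=N_0(a,b,I)$ such that $\gamma(r/N)(I)\ge\psi(\log N)$ whenever $N\ge N_0$ is coprime to $abr$.
\item Suppose that for every large $T$ there is an integer $0<N\le e^T$ with $\int\|Nx\|\,d\mu(x)\le\psi(T)$. Then $\mu$ is carried by the rational points.
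\item If the set of functions $x\mapsto e(a^kb^lx)$, $k,l\ge0$, has finite upper box dimension in $L^2(\mu)$, then $\mu$ is carried by the rational points.
\end{enumerate}
\end{theorem}

We compare this with earlier work. Furstenberg's theorem and compactness give $V(x,I,T)\ge cT$ in (1) and $\gamma(r/N)(I)\ge c/\log N$ in (3). We know of no earlier improvement of either bound by a power. The exponents $2$ in (1) and $0$ in (3) are optimal. Item (1) applies to all irrational algebraic numbers and to $e$ and $\pi$. Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV} proved effective density theorems under essentially the hypotheses of (1) and (3). Those theorems concern the first visit to a small interval, and not the number of visits. Stronger conclusions than (3) are known when the orbit has at least $N^\rho$ points \cite{BGK,ELMV}. In (3) there is no assumption on the size of the orbit.

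Items (4) and (5) are cases of the measure conjecture. The hypothesis in (5) forces discrete spectrum, so the entropy is zero and \cite{Ru,Jo} say nothing. Burton and Juschenko \cite{BJ} recently considered measures whose Kronecker factor carries the coordinate function at a quantified rate, and obtained bounds on their entropy at small scales. Under the rate in (5) we show that the measure is atomic. For semigroups of polynomial growth, which are not finitely generated, measure rigidity is due to Einsiedler and Fish \cite{EF}.

Theorem \ref{main} falls short of both conjectures. In particular, we do not obtain positive density of visits. Our constants are ineffective.

The proof starts from the observation that the pairs $(k,l)$ for which $a^kb^lx$ is near $0$ form convex polygons, one for each good approximation of $x$ by an element of $\Z[1/ab]$. We show that a square of side $Ls$ meets only $O(L\log L)$ polygons of diameter about $s$ or more, unless $s$ is one of few exceptional dyadic scales. Hence the polygons of a typical scale cover very little area, and a Cantor construction finds many points outside all of them.

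The use of the Subspace Theorem on $S$-units and on digit expansions goes back to \cite{BCZ,AB}. Our count of exceptional scales is modelled on the interval theorem of Evertse and Ferretti \cite{EvF}, whose bound contains the factor $2^{2n}$ in dimension $n$. We use the auxiliary polynomial of Schmidt \cite{Sc}, in the filtered form of Faltings and W\"ustholz \cite{FW}, and Evertse's version of Roth's lemma \cite{Ev}. We replace exterior powers by a degeneration of the flag of successive minima, which makes the dependence on $n$ polynomial.

Section \ref{s:pre} collects preliminaries. Section \ref{s:exc} counts exceptional scales, and Section \ref{s:count} counts approximants. Section \ref{s:reg} studies the polygons. Theorem \ref{main} is proved in Section \ref{s:proof}. The last three sections contain applications, counterexamples and questions.

\section{Preliminaries}\label{s:pre}

\subsubsection*{Standing assumptions}
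The integers $a,b$ are fixed, and $ab\ge6$. Let $S$ consist of $\infty$ and the primes dividing $ab$. Put $\nu=|S|$ and $\Z_S=\Z[1/ab]$. The letters $C,C_1,C_2,\dots$ denote positive constants depending only on $a$ and $b$, and $C$ may change from line to line. On $\R^2$ we use the maximum norm. For $y\in\N_0^2$ we write $u^y=a^{y_1}b^{y_2}$.

\subsubsection*{Heights}
The absolute values $|\cdot|_v$ on $\Q$ are the usual ones. For a reduced fraction put $\hgt(r/q)=\log\max(|r|,|q|)$. Then $|\log|\theta|_v|\le\hgt(\theta)$ for $\theta\ne0$ and every $v$.

Let $\xi\in\prod_{v\in S}\Q_v$. If $\ph\ne\ph'$ are in $\Z_S$, and $|\xi_v-\ph|_v$ and $|\xi_v-\ph'|_v$ are at most $e^{-m_v}$ for all $v\in S$, then the product formula gives
\begin{equation}\label{liou}
\sum_{v\in S}m_v\le\log2 .
\end{equation}

\subsubsection*{The lemmas of Siegel and Roth}
A system of at most $U/2$ homogeneous linear equations in $U$ unknowns, with integer coefficients bounded by $B\ge1$, has a non-zero integer solution bounded by $UB$ (see \cite{Sc}).

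Let $G\ne0$ be a polynomial which is homogeneous of degree $d_j$ in the pair $(X_j,Y_j)$ for $j=1,\dots,M$. Its \emph{index} at $((1:\beta_j))_j$ is the least value of $\sum_jk_j/d_j$ such that $\prod_j(Y_j-\beta_j)^{k_j}$ occurs in the Taylor expansion of $G|_{X_1=\dots=X_M=1}$. Let $\|G\|_1$ be the sum of the absolute values of the coefficients. The following is a special case of \cite[Theorem 3]{Ev}, with weakened constants.

\begin{theorem}[Evertse]\label{roth}
Let $M\ge3$, let $G$ have integer coefficients, and let $\beta_j\in\Q$. Suppose that $d_j\ge M^4d_{j+1}$ for $j<M$, and that
\[
d_j\hgt(\beta_j)>M^{4M}\big(d_1+\dots+d_M+\log\|G\|_1\big)\quad\text{for all }j.
\]
Then the index of $G$ at $((1:\beta_j))_j$ is less than $1$.
\end{theorem}

\subsubsection*{Subspaces}
A $k$-dimensional subspace $W\subset\Q^n$ has Pl\"ucker coordinates $p_B$, indexed by the $k$-element sets $B\subset\{1,\dots,n\}$. An \emph{exchange ratio} of $W$ is a quotient $p_{B'}/p_B$ of non-zero coordinates with $|B\setminus B'|=1$. By the basis exchange property, every quotient of non-zero Pl\"ucker coordinates is a product of at most $n$ exchange ratios.

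\subsubsection*{Furstenberg's theorem}
A proper closed subset of $\T$ which is mapped into itself by $\times a$ and $\times b$ is a finite set of rational points \cite{Fu}.

\medskip
We finish the section with two elementary facts.

\begin{lemma}\label{aux}
\begin{enumerate}
\item If $\|(ab)^jx\|<1/(2ab)$ for all $t\le j\le t'$, then $\|(ab)^tx\|\le(ab)^{t-t'}$.
\item For every non-empty open $I\subset\T$ and $\delta>0$ there are $Q,R\in\N$ with the following property. If $\|Qx\|\ge\delta$, then $u^yx\in I$ for some $y\in\{0,\dots,R\}^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) holds because $\|abx\|=ab\|x\|$ when $\|x\|<1/(2ab)$.

For (2), the points whose orbit misses $I$ form a proper closed invariant set. So some $Q\in\N$ maps all of them to $0$. The compact set $\{x\colon\|Qx\|\ge\delta\}$ is then covered by the open sets $\{x\colon u^yx\in I\}$, and hence by finitely many of them.
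\end{proof}

\section{Exceptional scales}\label{s:exc}

In this section we show that a gap in the successive minima of a twisted height can come from a subspace of large height at only a few scales.

\begin{definition}
Let $n\ge2$ and $\Theta>0$. For each $v\in S$ let $\Lambda_{v,1},\dots,\Lambda_{v,n}$ be linear forms on $\Q^n$ whose coefficient matrix and its inverse have entries in $\{0,\pm1\}$. Let $c_{v,i}$ be real numbers with $|c_{v,i}-c_{v,i'}|\le\Theta$. For $z\in\Q^n\setminus\{0\}$ put
\[
\|z\|_v=\max_ie^{c_{v,i}}|\Lambda_{v,i}(z)|_v\quad(v\in S),\qquad
\|z\|_v=\max_i|z_i|_v\quad(v\notin S).
\]
We call $h(z)=\sum_v\log\|z\|_v$ a \emph{twisted height of size $\Theta$}.
\end{definition}

The function $h$ is invariant under scaling and differs from the Weil height by a bounded amount. So there is a basis $g_1,\dots,g_n$ in which $g_l$ minimizes $h$ outside $\spn(g_1,\dots,g_{l-1})$. Put $h_l=h(g_l)$. Then $h_1\le\dots\le h_n$, and every vector with $h(z)<h_{k+1}$ lies in $\spn(g_1,\dots,g_k)$.

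\begin{lemma}\label{mink}
Suppose that $\sum_ic_{v,i}=0$ for each $v\in S$, and that $\Theta\ge\log n$. Then $|h_l|\le(\nu+1)\Theta$ for all $l$, and $\sum_lh_l\le Cn$.
\end{lemma}
\begin{proof}
The function $h$ differs from the Weil height by at most $\nu\Theta+\log n$. The Weil height is non-negative and vanishes on the standard basis. This gives the first claim.

The lattice $\{z\colon\|z\|_p\le1\text{ for all primes }p\}$ has covolume at most $\prod_{p\in S\setminus\{\infty\}}p^n$. The body $\{z\in\R^n\colon\|z\|_\infty\le1\}$ has volume $2^n$. Minkowski's second theorem gives the second claim.
\end{proof}

\begin{definition}
Let $0<\eps\le1$. The number $\Theta$ is \emph{$(n,\eps)$-exceptional} if there are a twisted height of size $\Theta$ on $\Q^n$ and $1\le k<n$ such that $h_{k+1}-h_k\ge\eps\Theta$ and $\spn(g_1,\dots,g_k)$ has an exchange ratio $\beta$ with $\hgt(\beta)\ge\eps\Theta$.
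\end{definition}

The next lemma isolates one exchange ratio. For $\omega\in\Z^n$ and $z\ne0$, put $o(z)=\min\{\omega_i\colon z_i\ne0\}$. Let $\widehat z$ be obtained from $z$ by keeping only the coordinates with $\omega_i=o(z)$.

\begin{lemma}\label{degen}
Let $g_1,\dots,g_n$ be a basis of $\Q^n$, and let $\beta$ be an exchange ratio of $W=\spn(g_1,\dots,g_k)$. There are $\omega\in\Z^n$, indices $i'\ne i''$, indices $l^-\le k<l^+$, and vectors $f_l\in g_l+\spn(g_1,\dots,g_{l-1})$ such that:
\begin{enumerate}
\item the vectors $\widehat f_l$ form a basis of $\Q^n$;
\item $\widehat f_{l^-}$ and $\widehat f_{l^+}$ span $\Q e_{i'}\oplus\Q e_{i''}$, and $\widehat f_{l^-}$ is proportional to $e_{i'}\pm\beta e_{i''}$;
\item every other $\widehat f_l$ is a multiple of a coordinate vector.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\beta=p_{B_0\cup\{i''\}}/p_{B_0\cup\{i'\}}$. Choose $\omega$ with $\omega_{i'}=\omega_{i''}=0$ and with all other entries distinct, negative on $B_0$ and positive elsewhere.

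Choose $f_l$ in $g_l+\spn(g_1,\dots,g_{l-1})$ with $o(f_l)$ maximal. If $\widehat f_l$ were a combination of the earlier $\widehat f_m$, a subtraction would increase $o(f_l)$. This proves (1). It follows that exactly two of the $\widehat f_l$ lie in $\Q e_{i'}\oplus\Q e_{i''}$, and that (3) holds for the others. It also follows that $\widehat z\in\spn(\widehat f_1,\dots,\widehat f_k)$ for every non-zero $z\in W$.

The space $W$ projects isomorphically onto the coordinates in $B_0\cup\{i'\}$. Lift the standard basis to $W$. By Cramer's rule, the lifts have initial parts $e_i$ for $i\in B_0$, and $e_{i'}\pm\beta e_{i''}$. These $k$ vectors therefore span $\spn(\widehat f_1,\dots,\widehat f_k)$, which proves (2).
\end{proof}

\begin{theorem}\label{scales}
Let $n\ge2$, $0<\eps\le1$ and $L\ge1$. The number of $j\in\N_0$ for which $2^jL$ is $(n,\eps)$-exceptional is at most $Cn\eps^{-2}\log(n/\eps)$.
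\end{theorem}
\begin{proof}
Put $M=\lceil C_1n\eps^{-2}\rceil$, with $C_1$ large. It suffices to show that there are no exceptional numbers $\Theta_1,\dots,\Theta_M$ such that $\Theta_1\ge M^{6M}$ and each $\Theta_{j+1}/\Theta_j$ is an integer at least $M^4$.

Suppose that there are. We attach an index $j$ to all data belonging to $\Theta_j$. Adding a constant to $c_{v,1},\dots,c_{v,n}$ only adds a constant to $h$, so we may assume that Lemma \ref{mink} applies. Put
\[
d_j=n\Theta_M/\Theta_j,\qquad E=d_j\Theta_j=n\Theta_M,\qquad D=d_1+\dots+d_M\le2d_1=2E/\Theta_1.
\]

\emph{Step 1: the weights.} For each $j$, apply Lemma \ref{degen} to an exchange ratio $\beta_j$ with $\hgt(\beta_j)\ge\eps\Theta_j$. Put $\Gamma_j=h_{j,l^+}-h_{j,l^-}$, so that
\[
\eps\Theta_j\le\Gamma_j\le2(\nu+1)\Theta_j.
\]
Let $w_{j,i}=h_{j,l}$ if $l\ne l^\pm$ and $\widehat f_{j,l}$ is a multiple of $e_i$. Let $w_{j,i'}=w_{j,i''}=h_{j,l^-}$. Then
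\begin{equation}\label{sumw}
\sum_iw_{j,i}=\sum_lh_{j,l}-\Gamma_j\le Cn-\eps\Theta_j .
\end{equation}

\emph{Step 2: the auxiliary polynomial.} We consider polynomials in $M$ blocks $X_j$ of $n$ variables, homogeneous of degree $d_j$ in $X_j$. Their monomials are indexed by arrays $\alpha=(\alpha_{j,i})$. Write $\langle\alpha,t\rangle=\sum_{j,i}\alpha_{j,i}t_{j,i}$.

Choose $\alpha$ uniformly at random. The blocks are independent. The sum $\sum_i\alpha_{j,i}t_{j,i}$ has mean $\frac{d_j}n\sum_it_{j,i}$. Its variance is $d_j(d_j+n)/(n+1)$ times the variance of the $n$ numbers $t_{j,i}$, by the covariance formula for the Dirichlet-multinomial distribution. If $|t_{j,i}|\le(\nu+1)\Theta_j$, then, since $d_j\ge n$, the variance of $\langle\alpha,t\rangle$ is at most $2(\nu+1)^2E^2M/n$. Put
\[
A=2(\nu+1)^{3/2}E\sqrt{M/n}.
\]
By Chebyshev's inequality, $\langle\alpha,t\rangle$ differs from its mean by more than $A$ with probability at most $1/(2\nu+2)$.

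We require the following of a polynomial $P$.
\begin{enumerate}
\item[(a)] For each $v\in S$, the expansion of $P$ in the monomials $\prod_{j,i}\Lambda_{j,v,i}(X_j)^{\alpha_{j,i}}$ involves only $\alpha$ with $\langle\alpha,c_v\rangle\ge-A$.
\item[(b)] The expansion of $P$ in the standard monomials involves only $\alpha$ with $\langle\alpha,w\rangle\le CD-\eps EM/n+A$.
\end{enumerate}
By \eqref{sumw} and the estimate above, the number of linear conditions is at most half the number of coefficients. There are at most $n^D$ coefficients, and the conditions have integer coefficients bounded by $n^D$. Siegel's lemma gives such a $P\ne0$ with integer coefficients and $\|P\|_1\le n^{3D}$.

\emph{Step 3: vanishing.} Substitute $X_j=\sum_lz_{j,l}g_{j,l}$, and let $q_\zeta$ be the coefficient of $z^\zeta$. For $v\in S$ we have $|\Lambda_{j,v,i}(g_{j,l})|_v\le e^{-c_{j,v,i}}\|g_{j,l}\|_v$. So (a) gives
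\[
|q_\zeta|_v\le e^A\prod_{j,l}\|g_{j,l}\|_v^{\zeta_{j,l}},
\]
with an additional factor $n^{5D}$ when $v=\infty$. For $v\notin S$ the same bound holds without $e^A$. By the product formula, $z^\zeta$ occurs only if
\begin{equation}\label{allowed}
\langle\zeta,h\rangle\ge-\nu A-5D\log n .
\end{equation}
The same holds for the substitution $X_j=\sum_lz_{j,l}f_{j,l}$, since the triangular change of basis only replaces variables by variables of equal or larger weight $h_{j,l}$.

\emph{Step 4: degeneration.} For $t\ne0$ let $U_t$ multiply the $i$th coordinate of the $j$th block by $t^{\omega_{j,i}}$. For a suitable integer $m$, the polynomial $t^mP(U_t^{-1}X)$ converges as $t\to0$ to a non-empty sum $P_0$ of terms of $P$. The vectors $t^{-o(f_{j,l})}U_tf_{j,l}$ converge to $\widehat f_{j,l}$. For each $t\ne0$, the expansion of $t^mP(U_t^{-1}X)$ in these vectors involves only monomials satisfying \eqref{allowed}. Hence so does the expansion of $P_0$ in the bases $(\widehat f_{j,l})_l$.

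Group the terms of $P_0$ according to their monomial in the variables other than $X_{j,i'}$ and $X_{j,i''}$. Let $\mathfrak mG$ be one non-zero group, where $\mathfrak m$ is that monomial. Then $G$ is a polynomial in the $M$ pairs $(X_{j,i'},X_{j,i''})$, homogeneous of degree at most $d_j$ in the $j$th pair. The change to the bases $(\widehat f_{j,l})_l$ preserves the grouping, so \eqref{allowed} holds for $\mathfrak mG$.

Let $\alpha$ be the exponent of a standard monomial of $\mathfrak mG$. A monomial $z^\zeta$ of $\mathfrak mG$ which has degree $k_j$ in $z_{j,l^+}$ satisfies $\langle\zeta,h\rangle=\langle\alpha,w\rangle+\sum_jk_j\Gamma_j$. From (b) and \eqref{allowed} we obtain
\[
2(\nu+1)E\sum_j\frac{k_j}{d_j}\ \ge\ \sum_jk_j\Gamma_j\ \ge\ \frac{\eps EM}{n}-(\nu+1)A-CD\log n .
\]
We have $D\log n\le E$ and $\eps\sqrt{M/n}\ge\sqrt{C_1}$. So for large $C_1$ the right-hand side is at least $2(\nu+1)E$, and $\sum_jk_j/d_j\ge1$.

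The linear form $z_{j,l^+}$ vanishes at $(1:\pm\beta_j)$. Multiply $G$ by powers of the $X_{j,i'}$ to make its degrees equal to $d_j$. The resulting polynomial has index at least $1$ at $((1:\pm\beta_j))_j$. On the other hand,
\[
d_j\hgt(\beta_j)\ge\eps d_1\Theta_1>M^{4M}\cdot2d_1(1+3\log n)\ge M^{4M}(D+\log\|G\|_1).
\]
This contradicts Theorem \ref{roth}.
\end{proof}

\section{Counting approximants}\label{s:count}

We now bound the number of good approximations to an arbitrary point of $\prod_{v\in S}\Q_v$. The point is not assumed to be algebraic.

\begin{definition}
Let $s>0$ and $L\ge1$. An \emph{$(s,L)$-family} consists of a point $\xi\in\prod_{v\in S}\Q_v$, distinct numbers $\ph_1,\dots,\ph_n\in\Z_S$, and real numbers $\lambda_v(i)$ such that, for all $v\in S$ and all $i,i'$,
\[
|\xi_v-\ph_i|_v\le e^{-\lambda_v(i)},\qquad
\sigma(i):=\sum_{v\in S}\lambda_v(i)\ge s,\qquad
|\lambda_v(i)-\lambda_v(i')|\le Ls .
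\]
For a non-empty set $J$ of indices and $i\in J$, put $\eta(J,i)=\sum_{v\in S}\max_J\lambda_v-\sigma(i)$.
\end{definition}

\begin{proposition}\label{count}
For $n\ge2$ and $L\ge1$ there is a set $\E(n,L)\subset\N_0$, with at most $Cn^3L^2\log(2nL)$ elements, which has the following property. If $j\notin\E(n,L)$ and $s=2^j$, then every $(s,L)$-family with index set $\mathcal I=\{1,\dots,n\}$ satisfies:
\begin{enumerate}
\item $n\le C_2L\log(2L)$;
\item $n\le\nu^{4\eta(\mathcal I,i)/s}$ for every $i\in\mathcal I$.
\end{enumerate}
\end{proposition}

Put $\eps=1/(8\nu nL)$. We let $\E(n,L)$ consist of those $j$ for which $2^jL$ is $(n,\eps)$-exceptional or $2^j<8\log(2n)$. Its size is bounded by Theorem \ref{scales}. For the rest of this section, fix $j\notin\E(n,L)$ and a family as in the proposition.

The proof needs two lemmas. Given a subspace $W\subset\Q^n$, the \emph{rank} $\rho(J)$ of $J\subset\mathcal I$ is the rank of the coordinate functionals $z\mapsto z_i$, $i\in J$, on $W$. A \emph{basis of $J$} is a maximal subset for which these functionals are independent. We write $\lambda_v(B)=\sum_{i\in B}\lambda_v(i)$.

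\begin{lemma}\label{ineq}
There is a subspace $W$ such that any two distinct indices are independent, and such that for every $J$ of rank $r+1\ge2$ and all bases $B_v$ of $J$,
\begin{equation}\label{star}
\sum_{v\in S}\Big(\lambda_v(B_v)-\max_{B_v}\lambda_v\Big)\le\tfrac34rs .
\end{equation}
\end{lemma}
\begin{proof}
After a translation we may assume that $\ph_1=0$. For $v\in S$, let $i_v$ maximize $\lambda_v$, and put $m_v=\min_i\lambda_v(i)$. Define a twisted height of size $Ls$ by
\[
\|z\|_v=\max\Big(e^{m_v}|z_{i_v}|_v,\ \max_{i\ne i_v}e^{\lambda_v(i)}|z_i-z_{i_v}|_v\Big).
\]
The vector $\boldsymbol\ph=(\ph_1,\dots,\ph_n)$ has $h(\boldsymbol\ph)\le\log2$. By \eqref{liou}, the vector $\mathbf1=(1,\dots,1)$ has $h(\mathbf1)=\sum_vm_v\le\log2$.

The interval $[s/4,s/2]$ contains an open interval $(t,t')$ of length $s/(8n)\ge\eps Ls$ which is free of the numbers $h_l$. Let $W$ be spanned by the $g_l$ with $h_l\le t$. Then $W$ contains $\mathbf1$ and $\boldsymbol\ph$. Since the $\ph_i$ are distinct, any two coordinate functionals are independent on $W$. Since $Ls$ is not exceptional, every quotient of non-zero Pl\"ucker coordinates of $W$ has height at most $n\eps Ls=s/(8\nu)$. This is also true, trivially, if $W=\Q^n$.

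Let $b_v$ maximize $\lambda_v$ on $B_v$. The $r$ forms $z_i-z_{b_v}$, $i\in B_v\setminus\{b_v\}$, are a basis of a space of functionals on $W$ which does not depend on $v$. This space consists of the combinations of the $z_i$, $i\in J$, that vanish at $\mathbf1$. Choose $r$ of the vectors $g_l\in W$ such that the determinant $\Xi_v$ of these forms on these vectors is non-zero. One choice serves for all $v$.

Extend a basis of $J$ by a set $B'$ to a basis of $\mathcal I$. Then $\Xi_v/\Xi_\infty=\pm p_{B_v\cup B'}/p_{B_\infty\cup B'}$, so this quotient has height at most $s/(8\nu)$.

For $i\in B_v$ we have $|z_i-z_{b_v}|_v\le e^{-\lambda_v(i)}\|z\|_v$, with an additional factor $2$ when $v=\infty$. Hence
\[
\log|\Xi_v|_v\le\sum_l\log\|g_l\|_v-\Big(\lambda_v(B_v)-\max_{B_v}\lambda_v\Big),
\]
where the sum is over the $r$ chosen vectors, and with an additional term $r\log(2n)$ when $v=\infty$. For $v\notin S$ we have $\log|\Xi_\infty|_v\le\sum_l\log\|g_l\|_v$. The product formula for $\Xi_\infty$ now bounds the left-hand side of \eqref{star} by
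\[
rs/2+r\log(2n)+s/8\le\tfrac34rs.\qedhere
\]
\end{proof}

Let $\tau_v(J)=\max_J\lambda_v-\min_J\lambda_v$, and let $\tau(J)=\max_v\tau_v(J)$. Note that $\eta(J,i)\le\nu\tau(J)$.

\begin{lemma}\label{matroid}
Let $J\subset\mathcal I$ be non-empty.
\begin{enumerate}
\item $|J|\le\nu^{\rho(J)-1}$.
\item $\rho(J)-1\le4\eta(J,i)/s$ for every $i\in J$.
\item Let $|J|\ge2$, and let $v$ satisfy $\tau_v(J)=\tau(J)$. Then $J$ is the disjoint union of non-empty sets $J'$ and $J''$ such that $\tau_v(J'),\tau_v(J'')\le\frac34\tau_v(J)$ and $\rho(J')+\rho(J'')\le\rho(J)+2\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
A set of rank one is a singleton, and (1) and (2) are clear for it. So let $\rho(J)=r+1\ge2$.

(1) For each $v$, choose a basis $B_v$ of $J$ greedily, in decreasing order of $\lambda_v$. Let $J_v$ consist of the elements of $J$ that depend on the first $r$ elements of $B_v$. Suppose that some $i\in J$ lies in no $J_v$. Then $\lambda_v\ge\lambda_v(i)$ on $B_v$ for every $v$. So the left-hand side of \eqref{star} is at least $r\sigma(i)\ge rs$, which is impossible. Thus $J$ is covered by $\nu$ sets of rank $r$, and (1) follows by induction.

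(2) Take all $B_v$ equal to one basis containing $i$. Then \eqref{star} gives $rs-\eta(J,i)\le\frac34rs$.

(3) Let $B^+$ and $B^-$ be bases of $J$ chosen greedily in decreasing and in increasing order of $\lambda_v$. Use $B^+$ at the place $v$ and $B^-$ at all other places. As in (2), we get from \eqref{star} that
\[
\lambda_v(B^+)-\lambda_v(B^-)\le\nu\tau(J).
\]
Put $J'_t=\{i\in J\colon\lambda_v(i)>t\}$ and $J''_t=J\setminus J'_t$. The greedy choice gives $|B^+\cap J'_t|=\rho(J'_t)$ and $|B^-\cap J''_t|=\rho(J''_t)$. Therefore
\[
\lambda_v(B^+)-\lambda_v(B^-)=\int_\R\big(\rho(J'_t)+\rho(J''_t)-\rho(J)\big)\,dt .
\]
The integrand is non-negative. So it is at most $2\nu$ for some $t$ in the middle half of $[\min_J\lambda_v,\max_J\lambda_v]$. Take $J'=J'_t$ and $J''=J''_t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Item (2) follows from Lemma \ref{matroid}(1) and (2).

For (1), put $m_0=\nu^{2\nu}$ and $f(J)=\rho(J)-2\nu$. By Lemma \ref{matroid}(1), $|J|>m_0$ implies $f(J)\ge2$. Let $k_v(J)$ be the least integer $k\ge0$ with $\tau_v(J)<(4/3)^ks/(4\nu)$, and put $k(J)=\sum_vk_v(J)$.

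If $|J|\ge2$, then $\tau(J)\ge s/(4\nu)$ by Lemma \ref{matroid}(2). So the sets in Lemma \ref{matroid}(3) satisfy $k(J'),k(J'')\le k(J)-1$. They also satisfy $f(J')+f(J'')\le f(J)$.

We claim that $|J|\le m_0k(J)f(J)$ whenever $|J|>m_0$, and we argue by induction on $|J|$. If both parts have at most $m_0$ elements, then $|J|\le2m_0$. If only $J'$ has more, then $|J|\le m_0+m_0(k(J)-1)f(J')$ and $f(J')\le f(J)$. If both have more, we add the two inductive bounds. The claim follows in each case.

Finally, $k(\mathcal I)\le C\log(2L)$, and $f(\mathcal I)\le4\nu L$ by Lemma \ref{matroid}(2).
\end{proof}

\section{Shadowing regions}\label{s:reg}

We now translate Proposition \ref{count} into a statement about orbits. For $v\in S$ and $y\in\R^2$ put
\[
\ell_v(y)=y_1\log|a|_v+y_2\log|b|_v.
\]
These forms add up to zero. They have no common non-zero root, because $a$ and $b$ are multiplicatively independent. So there is $\kappa\ge1$ such that
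\begin{equation}\label{kappa}
|\ell_v(y)|\le\kappa|y|,\qquad\sum_{v\in S}\max\big(\ell_v(y),\ell_v(y')\big)\ge|y-y'|/\kappa .
\end{equation}

\begin{definition}
Let $x\in\R$, and put $\xi_\infty=x$ and $\xi_p=0$ for $p\in S\setminus\{\infty\}$. The \emph{shadowing region} of $\ph\in\Z_S$ is the closed convex set
\[
\Delta_\ph=\{y\in\R^2\colon e^{\ell_v(y)}|\xi_v-\ph|_v\le1\text{ for all }v\in S\}.
\]
It is \emph{$s$-large} if it contains two points at distance at least $2\kappa s$. We count regions by their labels $\ph$.
\end{definition}

A point $y\in\N_0^2$ lies in $\Delta_\ph$ exactly when $u^y\ph\in\Z$ and $|u^yx-u^y\ph|\le1$.

Let $\Delta_\ph$ be $s$-large, and let $y\in\Delta_\ph$. By convexity there is $y'\in\Delta_\ph$ with $|y-y'|=\kappa s$. By \eqref{kappa}, the numbers $\lambda_v=\max(\ell_v(y),\ell_v(y'))$ satisfy
\begin{equation}\label{lambda}
|\xi_v-\ph|_v\le e^{-\lambda_v},\qquad\sum_{v\in S}\lambda_v\ge s,\qquad 0\le\lambda_v-\ell_v(y)\le\kappa^2s .
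\end{equation}

All squares below are closed and have sides parallel to the axes.

\begin{lemma}\label{square}
For every $i\ge1$ there is a set $\E_i\subset\N_0$, with at most $Ci^42^{5i}$ elements, which has the following property. For all $x\in\R$ and $j\notin\E_i$, a square of side $2^{i+j}$ meets at most $Ci2^i$ regions that are $2^j$-large.
\end{lemma}
\begin{proof}
By \eqref{lambda}, the $2^j$-large regions meeting the square give a $(2^j,L)$-family with $L=2\kappa^22^i$. Take an integer $n\ge2$ with $C_2L\log(2L)<n\le Ci2^i$, and put $\E_i=\E(n,L)$. By Proposition \ref{count}(1), there are fewer than $n$ such regions.
\end{proof}

The next lemma finds a place to begin a Cantor construction.

\begin{lemma}\label{start}
For every $L_0\in\N$ there are $c>0$ and $t_0$ with the following property. Let $t\ge t_0$ be an integer, and let $\|(ab)^tx\|\ge1/(2ab)$. Then for some $J$ with $2^J\ge ct$, the square $[0,2t]^2$ contains a square of side $2^JL_0$, with integer corners, which meets no $2^J$-large region.
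\end{lemma}
\begin{proof}
Fix an integer
\[
N>\nu^{4\nu(2\kappa L_0+\kappa^2)}+\kappa(2\nu\kappa L_0+1),
\]
and a power of two $K\ge N^2$. Let $r$ be the largest power of two not exceeding $t/(10L_0)$. Put $s=r/K$ and $y_*=(t,t)$.

If $y_*+[0,L_0r]^2$ meets no $r$-large region, we are done. Otherwise let $\Delta_{\ph_0}$ be an $r$-large region meeting it. By the assumption on $x$, this region does not contain both $y_*$ and $y_*+(2,2)$. So it has a boundary point $y_0$ within $L_0r+2$ of $y_*$. By convexity, the component of the boundary through $y_0$ has diameter at least $2r$. Choose boundary points $y_1,\dots,y_N$ with $|y_i-y_0|=iNs\le r$. Their mutual distances are at least $Ns$.

Suppose that for each $i=1,\dots,N$ there are an $s$-large region $\Delta_{\ph_i}$ with $\ph_i\ne\ph_0$, and a point $z_i\in\Delta_{\ph_i}$ with $|z_i-y_i|\le2L_0s$.

The numbers $\ph_i$ are then distinct. Indeed, if $\ph_i=\ph_{i'}$ with $i\ne i'$, apply \eqref{liou} to $\ph_0$ and $\ph_i$ with
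\[
m_v=\max(\ell_v(y_i),\ell_v(y_{i'}))-2\kappa L_0s.
\]
By \eqref{kappa} we have $\sum_vm_v\ge Ns/\kappa-2\nu\kappa L_0s>s>\log2$, a contradiction.

Put $\lambda_v(0)=\max_{1\le i\le N}\ell_v(y_i)$. For $i\ge1$, define $\lambda_v(i)$ by \eqref{lambda} at the point $z_i$. This gives an $(s,L)$-family $\ph_0,\dots,\ph_N$, where $L$ depends only on $a$, $b$ and $L_0$. We have $\lambda_v(i)\le\lambda_v(0)+(2\kappa L_0+\kappa^2)s$. For large $t$, the exponent of $s$ lies outside the finite set $\E(N+1,L)$. Then Proposition \ref{count}(2), applied with the index $0$, gives $N+1\le\nu^{4\nu(2\kappa L_0+\kappa^2)}$. This contradicts the choice of $N$.

Hence some $y_i$ has no $s$-large region other than $\Delta_{\ph_0}$ within distance $2L_0s$. By convexity, one of the four open quadrants with vertex $y_i$ misses $\Delta_{\ph_0}$. That quadrant contains a square of side $L_0s$, with integer corners, within distance $2L_0s$ of $y_i$. This square lies within $6L_0r<t$ of $y_*$, and we take $2^J=s$.
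\end{proof}

We can now prove the main estimate of the paper. Put $F(t)=\exp((\log t)^{6/7})$.

\begin{theorem}\label{core}
There are $\delta>0$ and $t_0$, depending only on $a$ and $b$, with the following property. If $t\ge t_0$ is an integer and $\|(ab)^tx\|\ge1/(2ab)$, then
\[
\#\{y\in\{0,\dots,2t\}^2\colon\|u^yx\|\ge\delta\}\ge t^2/F(t).
\]
\end{theorem}
\begin{proof}
Let $i_0$ be a constant to be fixed below. Take the square given by Lemma \ref{start} with $L_0=2^{i_0}$, and subdivide it dyadically into closed cells.

For $J\le j\le J+i_0$ let $\Omega_j$ be the whole square. For $j<J$ let $\Omega_j$ be the union of those cells of side $2^j$ in $\Omega_{j+1}$ that meet no $2^j$-large region. Let $A_j$ be the area of $\Omega_j$.

Suppose that $j<J$, $i\ge1$, $j+i\le J+i_0$ and $j\notin\E_i$. The set $\Omega_{j+1}$ is contained in $\Omega_{j+i}$, which consists of $4^{-j-i}A_{j+i}$ cells of side $2^{j+i}$. By Lemma \ref{square}, at most $Ci2^i4^{-j-i}A_{j+i}$ regions that are $2^j$-large meet $\Omega_{j+1}$. None of them is $2^{j+1}$-large, so each meets at most $C$ cells of side $2^j$. Therefore
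\begin{equation}\label{loss}
A_{j+1}-A_j\le C_3\,i\,2^{-i}A_{j+i},
\end{equation}
where $C_3$ does not depend on $i_0$.

Fix $i_0$ with $C_3i_02^{-0.9i_0}\le1-2^{-0.1}$. Then fix $j_0$ larger than every element of $\E_{i_0}$. Downward induction on $j$, using \eqref{loss} with $i=i_0$, shows that
\begin{equation}\label{crude}
A_j\ge2^{-0.1}A_{j+1}\qquad(j_0\le j<J+i_0).
\end{equation}

Now choose $i$ with $J^{1/6}\le2^i<2J^{1/6}$. For $j_0\le j\le J-i$ with $j\notin\E_i$, inequalities \eqref{loss} and \eqref{crude} give
\[
A_j\ge(1-C_3i2^{-0.9i})A_{j+1}.
\]
For the remaining values of $j$, of which there are at most $|\E_i|+i$, we use \eqref{crude}. For large $J$ this yields
\[
\log(A_J/A_{j_0})\le CJ^{0.85}\log J+CJ^{5/6}(\log J)^4=o(J^{6/7}).
\]
Since $ct\le2^J\le2t$, we get $A_{j_0}\ge t^2/F(t)$ for large $t$. The set $\Omega_{j_0}$ contains at least $A_{j_0}$ integer points.

Put $R=2^{j_0+1}\kappa$ and $\delta=(ab)^{-R}$. Suppose that $y\in\N_0^2$ and $|u^yx-m|<\delta$ for some $m\in\Z$. Then the region of $\ph=m/u^y$ contains $y+[0,R]^2$, so it is $2^{j_0}$-large. Hence $y\notin\Omega_{j_0}$, which completes the proof.
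\end{proof}

For measures, Theorem \ref{core} says that a measure which is close to $\delta_0$ must be exponentially concentrated at $0$.

\begin{corollary}\label{remez}
For every invariant probability measure $\mu$ and every integer $t\ge t_0$,
\[
\mu\{x\colon\|x\|>(ab)^{-t}\}\le25\,F(2t)\,\mu\{x\colon\|x\|\ge\delta\}.
\]
\end{corollary}
\begin{proof}
Suppose that $\|(ab)^tx\|>(ab)^{-t}$. By Lemma \ref{aux}(1), we have $\|(ab)^jx\|\ge1/(2ab)$ for some $t\le j\le2t$. By Theorem \ref{core}, at least $t^2/F(2t)$ of the $(4t+1)^2\le25t^2$ points $y\in\{0,\dots,4t\}^2$ satisfy $\|u^yx\|\ge\delta$. Integrate with respect to $\mu$ and use invariance.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

Let $\delta$ and $t_0$ be given by Theorem \ref{core}. Let $Q$ and $R$ be given by Lemma \ref{aux}(2) for $I$ and $\delta$. Each $y$ with $\|u^yQx\|\ge\delta$ produces a visit to $I$ in $y+\{0,\dots,R\}^2$. Each visit arises from at most $(R+1)^2$ such $y$. So Theorem \ref{core}, applied to $Qx$, gives
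\begin{equation}\label{visits}
V(x,I,2j+R)\ge\frac{j^2}{(R+1)^2F(j)}\qquad\text{if }j\ge t_0\text{ and }\|(ab)^jQx\|\ge\frac1{2ab}.
\end{equation}
We will also use that $F(T^B)\psi(T)\to0$ as $T\to\infty$, for every fixed $B$.

(1) Since $Qx$ is irrational and not a Liouville number, there is $A\in\N$ with $\|qQx\|>q^{-A}$ for all large $q$. Put $t=\lfloor T/(4A+4)\rfloor$. By Lemma \ref{aux}(1), for large $T$ some $j$ with $t\le j\le(A+1)t$ satisfies the condition in \eqref{visits}. As $2j+R\le T$, item (1) follows.

(2) The condition in \eqref{visits} holds for infinitely many $j$. Otherwise Lemma \ref{aux}(1) would make some $(ab)^jQx$ an integer. Take $T=3j$.

(3) Let $x=r/N$ with $N>Q$, and put $t=\lceil\log N\rceil$. Every point of the orbit of $Qx$ is at distance at least $1/N>(ab)^{-t}$ from $0$. For large $N$, Corollary \ref{remez} applied to $\gamma(Qx)$ gives
\[
\frac1{25F(2t)}\le\gamma(x)\{x'\colon\|Qx'\|\ge\delta\}\le(R+1)^2\gamma(x)(I).
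\]
This implies (3).

(4) For large $j$, let $N_j$ be the integer provided for $T=2^j$. Apply Corollary \ref{remez} with $t=4^j$ to the image of $\mu$ under $\times N_j$, which is invariant. With Markov's inequality we get
\[
\mu\{x\colon\|N_jx\|>6^{-4^j}\}\le25\,\delta^{-1}F(2\cdot4^j)\,\psi(2^j).
\]
The right-hand side is summable in $j$. By the Borel--Cantelli lemma, for $\mu$-almost every $x\in[0,1)$ and all large $j$ there is an integer $r_j$ with $|x-r_j/N_j|\le6^{-4^j}$. Since $N_jN_{j+1}\le e^{3\cdot2^j}$, the fractions $r_j/N_j$ and $r_{j+1}/N_{j+1}$ are equal for large $j$. So $x$ is rational.

(5) Choose $B$ larger than the box dimension. For large $T$ there are more than $T$ distinct integers $a^kb^l\le e^T$. Hence two of them, $u\ne u'$, satisfy $\|e(ux)-e(u'x)\|_{L^2(\mu)}\le T^{-1/B}$. Since $|e(\theta)-1|\ge4\|\theta\|$, the integer $N=|u-u'|$ satisfies
\[
\int\|Nx\|\,d\mu(x)\le T^{-1/B}\le\psi(T).
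\]
So (4) applies. \qed

\section{Applications}

\subsection{Exponential sums}
Item (3) gives a spectral gap for every group generated by $a$ and $b$ modulo $N$, whatever its size.

\begin{corollary}
Let $N$ be large and coprime to $abr$, and let $H$ be the subgroup of $(\Z/N\Z)^\times$ generated by $a$ and $b$. Then
\[
\Big|\frac1{|H|}\sum_{h\in H}e(rh/N)\Big|\le1-\exp\big(-(\log\log N)^{7/8}\big).
\]
\end{corollary}
\begin{proof}
The measure $\gamma(r/N)$ gives mass at least $m=\psi(\log N)$ to each of the intervals $(0,\frac16)$ and $(\frac12,\frac23)$. For $\theta$ in the first and $\theta'$ in the second we have $|e(\theta)+e(\theta')|\le1$. Pairing mass $m$ from each interval bounds the average by $(1-2m)+m$.
\end{proof}

\subsection{Factors of rotations}
One might try to disprove Furstenberg's conjecture by coding a toral rotation. Item (5) excludes every such coding that has some regularity.

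\begin{corollary}
Let $\alpha,\beta\in\T^m$. Let $f\colon\T^m\to\T$ be measurable, with $f(\theta+\alpha)=af(\theta)$ and $f(\theta+\beta)=bf(\theta)$ almost everywhere. If $e\circ f$ belongs to the Sobolev space $H^\sigma(\T^m)$ for some $\sigma>0$, then $f(\theta)$ is rational for almost every $\theta$.
\end{corollary}
\begin{proof}
The image $\mu$ of Haar measure under $f$ is invariant. Composition with $f$ is an isometry from $L^2(\mu)$ into $L^2(\T^m)$, and it maps the functions $e(a^kb^lx)$ to translates of $e\circ f$. The translate depends on the translation in a H\"older way, with exponent $\min(\sigma,1)$. So the set of translates has finite box dimension, and Theorem \ref{main}(5) applies.
\end{proof}

\section{Counterexamples}

We indicate why the hypotheses are needed.

\subsection{One map}
The number $\sum_j2^{-2^j}$ has bounded partial quotients \cite{Sh}. Under $\times2$, its orbit visits $(\frac13,\frac23)$ only $O(\log T)$ times up to time $T$. The periodic orbit of $1/N$, where $N=2^n-1$, gives this interval mass $O(1/\log N)$. So the analogues of (1)--(3) fail for a single map, as one expects from \cite{Si,GK}.

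\subsection{Liouville numbers}
Let $t_1=2$, $t_{j+1}=t_j^2$ and $x=\sum_j(ab)^{-t_j}$. For $T=t_{j+1}/2$ and $t_j\le k,l\le T$ we have $\|a^kb^lx\|\le2(ab)^{-T}$. So $V(x,(\frac13,\frac23),T)=O(T^{3/2})$ along this sequence of $T$. Thus (1) does not extend to all irrational numbers.

\subsection{Positive characteristic}
The analogue of $\times2,\times3$ over $\mathbb F_2$ is Ledrappier's system \cite{Le}. Pascal's triangle modulo $2$ extends to a point of this system, and it has only about $T^{\log3/\log2}$ non-zero entries in its first $T$ rows. Its triangles of zeros fill a fixed proportion of the remaining area at every dyadic scale. So Lemma \ref{square} and Theorem \ref{core} are false there. The step of our proof which does not carry over to positive characteristic is Theorem \ref{roth}.

\section{Open questions}

Two natural strengthenings remain out of reach.
\begin{enumerate}
\item Can $\psi$ be replaced by a positive constant in Theorem \ref{main}(3)? Equivalently, does every weak$*$ limit of distinct periodic measures have full support?
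\item Is every $\times2,\times3$-invariant measure with discrete spectrum atomic, without any assumption on the rate?
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AB} B. Adamczewski and Y. Bugeaud, \emph{On the complexity of algebraic numbers I. Expansions in integer bases}, Ann. of Math. 165 (2007), 547--565.
\bibitem{BGK} J. Bourgain, A. Glibichuk and S. Konyagin, \emph{Estimates for the number of sums and products and for exponential sums in fields of prime order}, J. London Math. Soc. 73 (2006), 380--398.
\bibitem{BLMV} J. Bourgain, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam. Systems 29 (2009), 1705--1722.
\bibitem{BCZ} Y. Bugeaud, P. Corvaja and U. Zannier, \emph{An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. 243 (2003), 79--84.
\bibitem{BJ} P. Burton and K. Juschenko, \emph{Entropic rates from eigenfunction structure for $\times2\times3$}, arXiv:2610.04745.
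\bibitem{BP} P. Burton and J. Panangaden, \emph{Formulations of Furstenberg's $\times2\times3$ conjecture in complex analysis and operator algebras}, arXiv:2410.22701.
\bibitem{EF} M. Einsiedler and A. Fish, \emph{Rigidity of measures invariant under the action of a multiplicative semigroup of polynomial growth on $\T$}, Ergodic Theory Dynam. Systems 30 (2010), 151--157.
\bibitem{ELMV} M. Einsiedler, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits on homogeneous spaces}, Duke Math. J. 148 (2009), 119--174.
\bibitem{Ev} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. 73 (1995), 215--248.
\bibitem{EvF} J.-H. Evertse and R. Ferretti, \emph{A further improvement of the Quantitative Subspace Theorem}, Ann. of Math. 177 (2013), 513--590.
\bibitem{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. 116 (1994), 109--138.
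\bibitem{Fu} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory 1 (1967), 1--49.
\bibitem{GK} K. Gelfert and D. Kwietniak, \emph{On density of ergodic measures and generic points}, arXiv:1404.0456.
\bibitem{Jo} A. Johnson, \emph{Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers}, Israel J. Math. 77 (1992), 211--240.
\bibitem{Le} F. Ledrappier, \emph{Un champ markovien peut \^etre d'entropie nulle et m\'elangeant}, C. R. Acad. Sci. Paris 287 (1978), 561--563.
\bibitem{LV} A. Levit and I. Vigdorovich, \emph{Characters of solvable groups, Hilbert--Schmidt stability and dense periodic measures}, arXiv:2206.02268.
\bibitem{Ma} B. Marcus, \emph{A note on periodic points for ergodic toral automorphisms}, Monatsh. Math. 89 (1980), 121--129.
\bibitem{Ru} D. Rudolph, \emph{$\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems 10 (1990), 395--406.
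\bibitem{Sc} W. M. Schmidt, \emph{Diophantine Approximation}, Lecture Notes in Math. 785, Springer, 1980.
\bibitem{Sh} J. Shallit, \emph{Simple continued fractions for some irrational numbers}, J. Number Theory 11 (1979), 209--217.
\bibitem{Si} K. Sigmund, \emph{On dynamical systems with the specification property}, Trans. Amer. Math. Soc. 190 (1974), 285--299.
\bibitem{Ya} R. Yaari, \emph{Density of finitely supported invariant measures for automorphisms of compact abelian groups}, arXiv:2507.14113.
\end{thebibliography}

\end{document}
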